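# A short proof of the Lafont–Wang theorem by an algebraic Gauss map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafont and Wang proved that, for almost all irreducible symmetric spaces of non-compact type of dimension $n$ and rank $r\ge2$, the cohomology classes of degree at least $n-r+2$ of the isometry group and of its cocompact lattices are bounded. We give a short proof with no boundary measures, no Hessian estimates and no exceptional cases. A commutator identity bounds the volume of a straight simplex by the volume of an algebraic map to a sphere, and Bézout's bound controls the latter. The argument works in all degrees above the splitting rank, in particular from degree $n-r+1$ on. With two more lemmas it shows that every continuous cohomology class of the group is bounded.

## 1. Introduction

Let $X=G/K$ be a symmetric space of non-compact type, of dimension $n$ and rank $r$, with $G=\mathrm{Isom}_0(X)$. Let $\Gamma<G$ be a torsion-free cocompact lattice. Consider the comparison maps
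$$\eta:H^p_{c,b}(G,\mathbb R)\to H^p_c(G,\mathbb R),\qquad \eta':H^p_b(\Gamma,\mathbb R)\to H^p(\Gamma,\mathbb R).$$

**Theorem (Lafont–Wang [LW]).** *Suppose that $X$ is irreducible, that $r\ge 2$, and that $X$ is neither $SL_3(\mathbb R)/SO(3)$ nor $SL_4(\mathbb R)/SO(4)$. Then $\eta$ and $\eta'$ are surjective for $p\ge n-r+2$.*

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. For $V\subset\mathfrak p$ put $\mathfrak z(V)=\{w\in\mathfrak p:[V,w]=0\}$. The *splitting rank* of $X$ is
$$s=\max_{0\ne v\in\mathfrak p}\dim\mathfrak z(v).$$
It is the largest dimension of a totally geodesic submanifold that splits off a line. We prove the following statement, which contains the Lafont–Wang theorem.

**Theorem A.** *For every $X$, the maps $\eta$ and $\eta'$ are surjective for all $p>s$. If $X$ is irreducible, then $s\le n-r$, so both maps are surjective for all $p\ge n-r+1$.*

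The complete proof is in Sections 2–4. Section 5, which is not needed for Theorem A, adds the following.

**Theorem B.** *For every $X$, the map $\eta$ is surjective in all degrees.*

Both theorems pass to any connected semisimple Lie group with finite centre and symmetric space $X$. Such a group maps onto $G$ with compact kernel. So it has the same continuous cohomology, by averaging over the kernel, and its torsion-free cocompact lattices embed as cocompact lattices in $G$.

### Previous results

The top degree is due to Lafont and Schmidt [LS]. They used the barycenter method of Besson, Courtois and Gallot [BCG] and the Jacobian estimate of Connell and Farb [CF]. The case of $SL_3(\mathbb R)$ needed a separate argument of Bucher-Karlsson [B1].

Lafont and Wang extended the Connell–Farb "eigenvalue matching" to lower degrees. Their proof uses Patterson–Sullivan measures, Hessians of Busemann functions, angle estimates near singular vectors, perturbations of frames, Hall's marriage theorem and a count of roots.

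By the same method, Kim and Kim [KK] treated codimension one and rank two, and Wang [W1] reached $p\ge s+2$, in each case excluding some small spaces. Lafont conjectured that $\eta'$ is surjective for $p\ge s+1$ when $X$ is irreducible; see [KK, §1]. Wang [W2] found lattices in $SL_m(\mathbb R)$, for every $m\ge3$, for which $\eta'$ is not surjective in degree $n-r$.

The surjectivity of $\eta$ in all degrees is Dupont's problem [D], stated as Conjecture 18.1 in [BIMW]. Other known cases include rank one, degree two [D], primary characteristic classes [G, B2], and the Hermitian and some further groups [HO].

### What is new

The main contribution is the proof, which uses none of the tools of the Lafont–Wang argument listed above. To my knowledge, the degree $s+1$ in Theorem A and the general case of Theorem B are also new. They settle Lafont's conjecture and Dupont's problem on $\eta$. By [W2], the bound $n-r+1$ cannot be lowered in general.

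Earlier proofs bound the Jacobian of a straight simplex with respect to a fixed metric on the standard simplex. We let the metric depend on the vertices, by pulling it back under a "Gauss map" $u$ to a unit sphere. There are then three steps.

1. In this metric, the images of any two unit tangent vectors have bounded Lie bracket (Lemma 2).
2. For $p>s$, bounded brackets force a bounded Jacobian (Lemma 4).
3. The metric has bounded total volume, because $u$ is algebraic of bounded degree (Lemma 5).

Several ingredients have well-known sources. Straightening by barycenters comes from [LS]. Our convex function is of Kempf–Ness type [KN], and Lemma 2 is modelled on the usual curvature computation for a moment-map quotient. Pairing large singular values with small ones is the idea behind [CF]. Algebraic complexity was used to bound characteristic classes in [G, B2], and $u$ is a relative of the torus orbits in Grassmannians studied in [GM].

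### Results used without proof

We use the basic structure theory of symmetric spaces [H, Kn], de Rham's theorem, and three classical facts.

* **Real Bézout bound** [M, Theorem 2]. A subset of $\mathbb R^N$ defined by polynomial equations of degree at most $d$ has at most $d(2d-1)^{N-1}$ connected components. In particular it has at most that many isolated points.
* **Van Est's theorem** [BW, IX.5]. The space $H^p_c(G,\mathbb R)$ is isomorphic to the finite-dimensional space $\Omega^p(X)^G$ of invariant $p$-forms.
* **Borel's theorem** [Bo]. The group $G$ has a torsion-free cocompact lattice.

## 2. Straight simplices and their Gauss maps

The letters $c,C$ denote positive constants that depend only on $X$ and $p$. They may change from line to line. Matrices carry the Hilbert–Schmidt inner product, with norm $|\cdot|$.

Identify $G$ with the identity component of $\mathrm{Aut}(\mathfrak g)$, a closed subgroup of $SL(\mathfrak g)$. Give $\mathfrak g$ the inner product $-B(\cdot,\theta\,\cdot)$, where $B$ is the Killing form and $\theta$ is the Cartan involution. Then $K$ acts orthogonally, $\mathfrak k$ acts by skew operators, $\mathfrak p$ acts by symmetric operators, and $|Y|=|\mathrm{ad}\,Y|$. Give $X$ the corresponding invariant metric.

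Put $m=\dim\mathfrak g$, and let $\rho$ be the natural representation of $G$ on
$$W=\Lambda^1\mathfrak g\otimes\Lambda^2\mathfrak g\otimes\cdots\otimes\Lambda^m\mathfrak g .$$
The matrix $\rho(g)$ is defined and polynomial for all $g\in\mathrm{End}(\mathfrak g)$. We let $\mathfrak g$ act on $W$ through $d\rho$, and on $\mathrm{End}(W)$ by left multiplication. In these actions too, $\mathfrak k$ is skew and $\mathfrak p$ is symmetric.

**Lemma 1.** *The function $g\mapsto|\rho(g)|$ is proper on $G$ and at least $1$. For $Z\in\mathfrak k$ and $g\in G$,*
$$|Z\rho(g)|\ge c\,|Z|\,|\rho(g)|.$$

*Proof.* Choose orthonormal bases $(e_j')$ and $(e_j)$ of $\mathfrak g$ with $ge'_j=\mu_je_j$, where $\mu_1\ge\dots\ge\mu_m>0$ and $\prod\mu_j=1$. Put
$$\xi=e_1\otimes(e_1\wedge e_2)\otimes\cdots\otimes(e_1\wedge\dots\wedge e_m),$$
and define $\xi'$ in the same way from $(e'_j)$. The largest singular value of $\rho(g)$ is $\mu=\prod_k(\mu_1\cdots\mu_k)$, and $\rho(g)\xi'=\mu\xi$. Each factor $\mu_1\cdots\mu_k$ is at least $1$, so
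$$1\le\mu_1\le\mu\le|\rho(g)|\le C\mu .$$
This gives the first assertion.

Let $(z_{ij})$ be the skew matrix of $\mathrm{ad}\,Z$ in the basis $(e_j)$. The Leibniz rule gives
$$|Z\xi|^2=\sum_k\sum_{i\le k<j}z_{ji}^2\ge\tfrac12|Z|^2 .$$
Hence $|Z\rho(g)|\ge|Z\rho(g)\xi'|=\mu|Z\xi|\ge c|Z||\rho(g)|$. ∎

Fix points $x_i=g_iK$ for $0\le i\le p$. For $t$ in the standard simplex $\Delta=\{t_i\ge0,\ \sum t_i=1\}$, define a function on $X$ by
$$F_t(gK)=\sum_{i=0}^p t_i\log|\rho(g^{-1}g_i)| .$$
It is proper and bounded below by Lemma 1.

Its Hessian is positive definite. Indeed, along a geodesic $z\mapsto g\exp(zw)K$ with $0\neq w\in\mathfrak p$, each logarithm has the form $\frac12\log\sum_j\kappa_je^{-2z\lambda_j}$. Here the $\lambda_j$ are the eigenvalues of $d\rho(w)$, and all $\kappa_j>0$ because $\rho(g^{-1}g_i)$ is invertible. The operator $d\rho(w)$ is traceless, and it is nonzero by properness, so the $\lambda_j$ are not all equal. The second derivative is therefore positive, by the Cauchy–Schwarz inequality.

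Thus $F_t$ has a unique critical point $\sigma(t)$. This defines the **straight simplex**
$$\sigma=\sigma[x_0,\dots,x_p]:\Delta\to X .$$
By the implicit function theorem it is smooth, jointly in $t$ and the $x_i$. The construction is $G$-equivariant and compatible with taking faces.

Write $\sigma(t)=g(t)K$ with $g(t)\in\exp\mathfrak p$. On the open simplex $\Delta^\circ$ define the **Gauss map**
$$u=(u_0,\dots,u_p):\Delta^\circ\to E=\mathrm{End}(W)^{p+1},\qquad u_i(t)=a_i(t)\,\rho\big(g(t)^{-1}g_i\big),$$
where $a_i(t)>0$ is chosen so that $|u_i(t)|^2=t_i$. Then $|u|=1$. Since $t$ is a smooth function of $u$, the map $u$ is an immersion.

Let $\mathfrak g$ act diagonally on $E$. The derivative of $F_t(g(t)\exp(zw)K)$ at $z=0$ is $-\langle wu,u\rangle$. So the condition that $g(t)K$ is the critical point reads
$$\langle wu,u\rangle=0\qquad\text{for all }w\in\mathfrak p. \tag{1}$$
Lemma 1 gives
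$$|Zu|\ge c|Z|\qquad\text{for all }Z\in\mathfrak k. \tag{2}$$

## 3. The volume bound

Let $L_t:T_t\Delta^\circ\to\mathfrak p$ be $d\sigma_t$ followed by translation by $g(t)^{-1}$. Equivalently, $L_t$ is the $\mathfrak p$-component of $g^{-1}dg$.

**Lemma 2.** *For all $\tau,\tau'\in T_t\Delta^\circ$,*
$$\big|[L_t\tau,L_t\tau']\big|\le C\,|du(\tau)|\,|du(\tau')| .$$

*Proof.* Write $g^{-1}dg(\tau)=v+Y$ with $v=L_t\tau\in\mathfrak p$ and $Y\in\mathfrak k$. Let $D$ be the operator on $E$ that multiplies the $i$-th component by the scalar $d\log a_i(\tau)$. It commutes with $\mathfrak g$. Differentiating the definition of $u$ gives
$$du(\tau)=Au-Yu,\qquad\text{where } A=D-v\text{ is symmetric.}$$

For any symmetric operator $S$ we have $2\langle Su,Yu\rangle=\langle[S,Y]u,u\rangle$. If $S=A$ or $S\in\mathfrak p$, then $[S,Y]\in\mathfrak p$, so this vanishes by (1). Thus $Yu$ is orthogonal to $Au$ and to $\mathfrak pu$. Differentiating (1) shows that $du(\tau)$ is also orthogonal to $\mathfrak pu$. Therefore
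$$|Au|\le|du(\tau)|\qquad\text{and}\qquad Au\perp\mathfrak pu. \tag{3}$$

Define $v'$ and $A'$ in the same way from $\tau'$. The element $Z=[v,v']\in\mathfrak k$ acts on $E$ as $AA'-A'A$. Since $[A,Z]$ and $[A',Z]$ lie in $\mathfrak p$, the orthogonality in (3) gives
$$
\begin{aligned}
|Zu|^2&=\langle AZu,A'u\rangle-\langle A'Zu,Au\rangle\\
&=\langle ZAu,A'u\rangle-\langle ZA'u,Au\rangle\ \le\ C\,|Z|\,|Au|\,|A'u| .
\end{aligned}
$$
Now apply (2) on the left and (3) on the right. ∎

Every abelian subspace of $\mathfrak p$ lies in a maximal one, $\mathfrak a$, which has dimension $r$. There is an orthogonal root decomposition $\mathfrak p=\mathfrak a\oplus\bigoplus_{\alpha>0}\mathfrak p_\alpha$, and
$$|[h,w]|^2=\sum_{\alpha>0}\alpha(h)^2|w_\alpha|^2\qquad(h\in\mathfrak a,\ w\in\mathfrak p). \tag{4}$$
So for $V\subset\mathfrak a$, the space $\mathfrak z(V)$ is the sum of $\mathfrak a$ and those $\mathfrak p_\alpha$ with $\alpha|_V=0$.

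**Lemma 3.** *(a) If $V\subset\mathfrak p$ is an abelian subspace of dimension $k\ge1$, then $\dim\mathfrak z(V)\le s+1-k$.*

*(b) If $X$ is irreducible, then $s\le n-r$.*

*Proof.* (a) For $k=1$ this is the definition of $s$. For $k>1$, choose $\mathfrak a\supset V$ and a root $\alpha$ with $\alpha|_V\ne0$. Then $\mathfrak z(V\cap\ker\alpha)$ strictly contains $\mathfrak z(V)$, and we conclude by induction.

(b) Let $0\ne v\in\mathfrak a$, and let $U\neq0$ be the span of the roots that do not vanish on $v$. The reflection in any root $\beta$ preserves $U$, because either $\beta\in U$ or the reflection fixes $v$. The Weyl group acts irreducibly, so $U=\mathfrak a^*$. Hence at least $r$ positive roots are nonzero on $v$, and $\dim\mathfrak z(v)\le n-r$. ∎

For a linear map $L$ from a $p$-dimensional Euclidean space, let $\mathrm{Jac}\,L$ be the product of its $p$ singular values.

**Lemma 4.** *Let $p>s$. If $L:\mathbb R^p\to\mathfrak p$ is linear and $|[Lx,Ly]|\le|x||y|$ for all $x,y$, then $\mathrm{Jac}\,L\le C$.*

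*Proof.* We may assume that $L$ is injective. Write $Le_i=\lambda_iw_i$, with $(e_i)$ and $(w_i)$ orthonormal and $\lambda_1\ge\dots\ge\lambda_p>0$.

Let $1\le k\le l$ with $k+l=p+1$. The brackets $[w_i,w_j]$ with $i\le k$ and $j\le l$ cannot all vanish. Otherwise $V=\mathrm{span}(w_1,\dots,w_k)$ would be abelian with $\dim\mathfrak z(V)\ge l>s+1-k$, contrary to Lemma 3(a).

The set of orthonormal $p$-frames in $\mathfrak p$ is compact, so one of these brackets has norm at least $c$. For that pair $i,j$,
$$c\,\lambda_k\lambda_l\le\lambda_i\lambda_j\,|[w_i,w_j]|\le1 .$$
Hence $(\mathrm{Jac}\,L)^2=\prod_{k=1}^p\lambda_k\lambda_{p+1-k}\le c^{-p}$. ∎

**Lemma 5.** $\displaystyle\int_{\Delta^\circ}\mathrm{Jac}\,du\le C$.

*Proof.* Fix orthonormal coordinates on $E$. By the Cauchy–Binet formula, $\mathrm{Jac}\,du\le\sum_\pi|\det d(\pi\circ u)|$, where $\pi$ runs over the coordinate projections $E\to\mathbb R^p$. Each $\pi\circ u$ takes values in $[-1,1]^p$. By the change of variables formula, it suffices to bound uniformly the number of isolated points in each fibre $(\pi\circ u)^{-1}(y)$.

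Take unknowns $t,a\in\mathbb R^{p+1}$ and a symmetric matrix $b\in\mathrm{End}(\mathfrak g)$, and abbreviate $q=(a_i\rho(bg_i))_i\in E$. Consider the equations
$$b[\cdot,\cdot]=[b\,\cdot,b\,\cdot],\qquad \sum t_i=1,\qquad|q_i|^2=t_i,\qquad\langle wq,q\rangle=0\ \ (w\in\mathfrak p),\qquad\pi(q)=y .$$
They are polynomial, with degrees bounded independently of the $g_i$ and $y$.

The positive definite symmetric automorphisms of $\mathfrak g$ are exactly the elements of $\exp\mathfrak p$. By (1) and the uniqueness of the critical point, the solutions with $b$ positive definite and all $a_i>0$ are exactly the triples $(t,a(t),g(t)^{-1})$ with $t$ in the fibre. So the fibre is homeomorphic to an open subset of the solution set. The real Bézout bound finishes the proof. ∎

**Proposition 6.** *If $p>s$, every straight $p$-simplex has volume $\int_\Delta\mathrm{Jac}\,d\sigma\le C$.*

*Proof.* Give $T_t\Delta^\circ$ the Euclidean norm $|du(\cdot)|$. By Lemma 2, a fixed positive multiple of $L_t$ satisfies the hypothesis of Lemma 4. Hence $\mathrm{Jac}\,d\sigma\le C\,\mathrm{Jac}\,du$ on $\Delta^\circ$. Integrate and apply Lemma 5. ∎

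## 4. Proof of Theorem A

This step is standard. For a closed $p$-form $\omega$ on $X$, put
$$f_\omega(g_0,\dots,g_p)=\int_{\sigma[g_0K,\dots,g_pK]}\omega .$$
This function is continuous, and it is a cocycle by Stokes' theorem. It is invariant under every subgroup of $G$ that preserves $\omega$. If $p>s$ and $\omega$ has bounded norm, then $f_\omega$ is bounded by Proposition 6.

*The lattice.* The homogeneous bar complex of $\Gamma$ and the smooth singular chain complex of $X$ are free $\mathbb R\Gamma$-resolutions of $\mathbb R$. The map $(\gamma_0,\dots,\gamma_p)\mapsto\sigma[\gamma_0K,\dots,\gamma_pK]$ is an equivariant chain map between them that preserves the augmentation. It is therefore an equivariant homotopy equivalence. By de Rham's theorem, $\omega\mapsto f_\omega|_{\Gamma^{p+1}}$ induces an isomorphism
$$H^p_{dR}(\Gamma\backslash X)\cong H^p(\Gamma,\mathbb R). \tag{5}$$
Forms on the compact manifold $\Gamma\backslash X$ have bounded norm. So $\eta'$ is surjective for $p>s$.

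*The group.* A nonzero $G$-invariant form $\omega$ is parallel. It is thus harmonic on $\Gamma\backslash X$ and defines a nonzero de Rham class there. By (5), the class $[f_\omega]\in H^p_c(G,\mathbb R)$ has nonzero restriction to $\Gamma$. So the linear map
$$\Omega^p(X)^G\to H^p_c(G,\mathbb R),\qquad\omega\mapsto[f_\omega], \tag{6}$$
is injective in every degree. By van Est's theorem the two spaces have the same finite dimension, so (6) is bijective. Invariant forms have constant norm, so $\eta$ is surjective for $p>s$.

Together with Lemma 3(b), this proves Theorem A, and hence the Lafont–Wang theorem. ∎

## 5. Complement: invariant forms of any degree

The hypothesis $p>s$ entered only through Lemma 4. For invariant forms we can replace that lemma by a statement valid in every degree.

Fix $p\ge1$ and $\omega\in\Omega^p(X)^G$, viewed as a $K$-invariant alternating form on $\mathfrak p$. Fix also $\mathfrak a$ and a system of simple roots. Constants may now depend on $\omega$.

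**Lemma 7.** *If $h\in\mathfrak p$ commutes with $w_2,\dots,w_p\in\mathfrak p$, then $\omega(h,w_2,\dots,w_p)=0$.*

*Proof.* This is a Bochner-type computation. Let $(Z_l)$ be an orthonormal basis of $\mathfrak k$. For $x\in\mathfrak p$,
$$\sum_l\langle[Z_l,h],[Z_l,x]\rangle=\mathrm{tr}(\mathrm{ad}\,x\,\mathrm{ad}\,h|_{\mathfrak k})=\tfrac12\langle h,x\rangle,$$
because $\mathrm{ad}\,x$ and $\mathrm{ad}\,h$ are symmetric and exchange $\mathfrak k$ and $\mathfrak p$. Thus $\sum_l[Z_l,[Z_l,h]]=-h/2$. The $\mathfrak k$-invariance of $\omega$ now gives
$$\tfrac12\,\omega(h,w_2,\dots,w_p)=\sum_{j=2}^p\sum_l\omega\big([Z_l,h],w_2,\dots,[Z_l,w_j],\dots,w_p\big).$$

The tensor $\sum_l[Z_l,h]\otimes[Z_l,w_j]$ pairs with $x\otimes y\in\mathfrak p\otimes\mathfrak p$ to give
$$\langle[h,x],[w_j,y]\rangle=\langle x,\mathrm{ad}\,h\;\mathrm{ad}\,w_j\,(y)\rangle .$$
This is symmetric in $x$ and $y$, since $\mathrm{ad}\,h$ and $\mathrm{ad}\,w_j$ are commuting symmetric operators. As $\omega$ is alternating, each inner sum vanishes. ∎

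The next proof splits at a spectral gap, as is usual for almost commuting matrices (compare [PS]).

**Lemma 8.** *Suppose that $v_1,\dots,v_p\in\mathfrak p$ satisfy $|[v_i,v_j]|\le1$ for all $i,j$. After applying a single element of $K$ to all of them, we can write $v_i=h_i+w_i$ with $h_i\in\mathfrak a$, $w_i\perp\mathfrak a$, and*
$$|w_j|\le C,\qquad|[h_i,w_j]|\le C\qquad\text{for all }i,j .$$

*Proof.* For a set $\Theta$ of simple roots, let $\mathfrak a_\Theta=\bigcap_{\alpha\in\Theta}\ker\alpha$ and $\mathfrak p_\Theta=\mathfrak z(\mathfrak a_\Theta)$. Let $K_\Theta\subset K$ be the pointwise stabilizer of $\mathfrak a_\Theta$. By induction on $|\Theta|$, we prove the lemma for $v_i\in\mathfrak p_\Theta$, using only elements of $K_\Theta$. The full set of simple roots gives the statement.

Subtracting from each $v_i$ its component in $\mathfrak a_\Theta$ changes neither the hypothesis nor the conclusion. So assume that all $v_i\perp\mathfrak a_\Theta$. Relabel so that $\ell=|v_1|$ is the largest of the norms. If $\ell\le1$ there is nothing to prove. This covers $\Theta=\emptyset$, where $\ell=0$.

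Suppose $\ell>1$. Apply the usual conjugacy theorem in the centralizer of $\mathfrak a_\Theta$. It gives an element of $K_\Theta$ that moves $v_1$ into $\mathfrak a$, with $\alpha(v_1)\ge0$ for all $\alpha\in\Theta$. Since $v_1\perp\mathfrak a_\Theta$, some $\beta\in\Theta$ has $\beta(v_1)\ge c\ell$.

Put $\Theta'=\Theta\setminus\{\beta\}$, and write $v_j=v_j'+v_j''$ with $v'_j\in\mathfrak p_{\Theta'}$ and $v_j''\perp\mathfrak p_{\Theta'}$. Every positive root $\alpha$ occurring in $v''_j$ is a sum of elements of $\Theta$ that includes $\beta$, so $\alpha(v_1)\ge c\ell$. Applying (4) to $[v_1,v_j]$ gives $|v_j''|\le C/\ell$. Since $|v_j'|\le\ell$, it follows that $|[v_i',v_j']|\le C$.

Apply the induction hypothesis to a fixed multiple of $(v_j')$. The resulting element of $K_{\Theta'}\subset K_\Theta$ keeps each $v_j''$ orthogonal to $\mathfrak p_{\Theta'}\supset\mathfrak a$. Adding back $v_j''$ therefore leaves $h_j$ unchanged and changes $w_j$ by a vector of norm at most $C/\ell$. As $|h_i|\le\ell$, both bounds persist. ∎

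**Proposition 9.** *If $v_1,\dots,v_p\in\mathfrak p$ and $|[v_i,v_j]|\le1$ for all $i,j$, then $|\omega(v_1,\dots,v_p)|\le C$.*

*Proof.* Choose an orthonormal basis $(b_\nu)$ of the orthogonal complement of $\mathfrak a$ in $\mathfrak p$, with $b_\nu\in\mathfrak p_{\alpha_\nu}$. Put $\phi_\nu=\langle b_\nu,\cdot\rangle$, and extend forms on $\mathfrak a$ to $\mathfrak p$ by orthogonal projection.

Since $\omega$ is $K$-invariant, Lemma 8 and (4) let us assume that
$$|\phi_\nu(v_j)|\le C,\qquad|\alpha_\nu(v_i)\phi_\nu(v_j)|\le C\qquad\text{for all }\nu,i,j.$$
It thus suffices to show that $\omega$ lies in the algebra generated by the forms $\phi_\nu$ and $\alpha_\nu\wedge\phi_\nu$.

Expand
$$\omega=\sum_I\psi_I\wedge\bigwedge_{\nu\in I}\phi_\nu,\qquad\psi_I\in\Lambda^{p-|I|}\mathfrak a^* .$$
Suppose that $h\in\mathfrak a$ is killed by all $\alpha_\nu$ with $\nu\in I$. Then $h$ commutes with $\mathfrak a$ and with these $b_\nu$, so Lemma 7 gives $\iota_h\psi_I=0$. Hence $\psi_I$ is a linear combination of products $\bigwedge_{\nu\in J}\alpha_\nu$ with $J\subset I$. Pairing each such $\alpha_\nu$ with its $\phi_\nu$ finishes the proof. ∎

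*Proof of Theorem B.* Degree $0$ is trivial, so let $p\ge1$. At $t\in\Delta^\circ$, choose $\tau_1,\dots,\tau_p$ so that the vectors $du(\tau_i)$ are orthonormal. By Lemma 2, Proposition 9 applies to a fixed positive multiple of $(L_t\tau_i)$. Therefore $|\sigma^*\omega|\le C\,\mathrm{Jac}\,du$. By Lemma 5, the cocycle $f_\omega$ is bounded. Since (6) is bijective, every class in $H^p_c(G,\mathbb R)$ has a bounded representative. ∎

## References

[B1] M. Bucher-Karlsson, *Simplicial volume of locally symmetric spaces covered by $SL_3\mathbb R/SO(3)$*, Geom. Dedicata 125 (2007), 203–224.

[B2] M. Bucher-Karlsson, *Finiteness properties of characteristic classes of flat bundles*, Enseign. Math. 53 (2007), 33–66.

[BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995), 731–799.

[BIMW] M. Burger, A. Iozzi, N. Monod, A. Wienhard, *Bounds for cohomology classes*, Enseign. Math. 54 (2008), 52–54.

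[Bo] A. Borel, *Compact Clifford–Klein forms of symmetric spaces*, Topology 2 (1963), 111–122.

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., Amer. Math. Soc., 2000.

[CF] C. Connell, B. Farb, *The degree theorem in higher rank*, J. Differential Geom. 65 (2003), 19–59; erratum, ibid. 105 (2017).

[D] J. L. Dupont, *Bounds for characteristic numbers of flat bundles*, Lecture Notes in Math. 763, Springer, 1979, 109–119.

[G] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982), 5–99.

[GM] I. M. Gelfand, R. D. MacPherson, *Geometry in Grassmannians and a generalization of the dilogarithm*, Adv. Math. 44 (1982), 279–312.

[H] S. Helgason, *Differential Geometry, Lie Groups, and Symmetric Spaces*, Academic Press, 1978.

[HO] T. Hartnick, A. Ott, *Surjectivity of the comparison map in bounded cohomology for Hermitian Lie groups*, Int. Math. Res. Not. (2012); arXiv:0905.3395.

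[KK] S. Kim, I. Kim, *Simplicial volume, barycenter method, and bounded cohomology*, arXiv:1503.02381.

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732, Springer, 1979, 233–243.

[Kn] A. W. Knapp, *Lie Groups Beyond an Introduction*, 2nd ed., Birkhäuser, 2002.

[LS] J.-F. Lafont, B. Schmidt, *Simplicial volume of closed locally symmetric spaces of non-compact type*, Acta Math. 197 (2006), 129–143.

[LW] J.-F. Lafont, S. Wang, *Barycentric straightening and bounded cohomology*, J. Eur. Math. Soc. 21 (2019), 381–403.

[M] J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964), 275–280.

[PS] C. Pearcy, A. Shields, *Almost commuting matrices*, J. Funct. Anal. 33 (1979), 332–338.

[W1] S. Wang, *On splitting rank of non-compact-type symmetric spaces and bounded cohomology*, J. Topol. Anal. 12 (2020).

[W2] S. Wang, *Geometric cycles and bounded cohomology for a cocompact lattice in $SL_n(\mathbb R)$*, arXiv:2010.08594.
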